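# The nonlinear Carleson–Hunt theorem and bounded eigenfunctions for square-integrable potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Carleson–Hunt theorem for the $SU(1,1)$ nonlinear Fourier transform. It gives the maximal inequality conjectured by Muscalu, Tao and Thiele, in strong-type form. We also show that Schrödinger operators with $L^2$ potentials, on a free or periodic background, have bounded eigenfunctions at almost every energy in the bands. The WKB amplitude is correct for these potentials, but the WKB phase can fail. Boundedness of eigenfunctions already follows from a local log-log condition on the spectral density.

## 1. Introduction

For $F\in L^1_{\rm loc}(\mathbb R)$ and $I=[s,t]$, let $G_I(k)$ be the value at $x=t$ of the solution of
$$G'=\begin{pmatrix}0&F(x)e^{2ikx}\\ \overline{F(x)}e^{-2ikx}&0\end{pmatrix}G,\qquad G(s)=\mathrm{Id}.$$
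For real $k$ we have $G_I=\begin{pmatrix}a_I&\bar b_I\\ b_I&\bar a_I\end{pmatrix}$ with $|a_I|^2-|b_I|^2=1$. The nonlinear Plancherel identity (see [MTT1]) is
$$\int_{\mathbb R}\log|a_I|\,dk=\frac\pi2\int_I|F|^2.\tag{1.1}$$
The nonlinear Carleson problem asks for a maximal version of (1.1). Its Schrödinger counterpart asks whether eigenfunctions are bounded at almost every positive energy when the potential is in $L^2$.

### Previous results

- For $L^p$ potentials with $p<2$, Christ and Kiselev [CK] proved boundedness and WKB asymptotics almost everywhere. Liu [Li] extended this to periodic backgrounds and recorded $p=2$ as open even on the free background. The result is false for $p>2$ [KLS].
- At $p=2$ the absolutely continuous spectrum survives [DK, Ki], but the multilinear method fails [MTT2]. Muscalu, Tao and Thiele [MTT1] posed the maximal problem and proved a weak-type bound in a Cantor group model. Quantitative conjectures on the circle are discussed in [D1].
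- Poltoratski [P1] studied almost everywhere convergence through resonances. His August 2026 paper [P2] describes [P1] as giving convergence along suitable sequences of times, and states the general problem as open. It proves a localized weak-type estimate, and convergence of $|a|$, under the extra assumption $\sup_n\int_{2^n}^{2^{n+1}}|F|<\infty$. Lacunary truncations and sparse potentials are treated in [Mn, D4].
- Denisov [D2, D3] showed that the *argument* of $a$ can diverge everywhere. He left open the convergence of $b/\bar a$.
- Absolutely continuous spectrum alone does not imply almost everywhere bounded eigenfunctions (Avila [Av]).

### New results

**Theorem A.** *Let $\frac12<r<\infty$. Let $F\in L^1$ have compact support, and put $a=a_I$ for any $I\supset\operatorname{supp}F$. Then*
$$\int_{\mathbb R}\sup_I(\log|a_I|)^r\,dk\le C_r\int_{\mathbb R}(\log|a|)^r\,dk .$$
*Consequently, for every $F\in L^2(\mathbb R)$,*
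$$\int_{\mathbb R}\sup_I\log|a_I|\,dk\le C\|F\|_2^2,\tag{1.2}$$
*and for a.e. $k$ the ratio $b_{[0,t]}/\bar a_{[0,t]}$ converges in the open unit disc as $t\to\infty$.*

To leading order, $\log|a_I|^2=|\int_IFe^{2ikx}dx|^2$. So $r>\frac12$ corresponds to the full range $1<2r<\infty$ of the linear Carleson–Hunt theorem. Our proof does not use that theorem.

**Theorem B.** *Let $V_0$ be real, 1-periodic and locally integrable. Let $V$ be real with $\sum_{n\ge0}(\int_n^{n+1}|V|)^2<\infty$, for instance $V\in L^2$. For a.e. $E$ in the bands of $-d^2/dx^2+V_0$, all solutions of $-\psi''+(V_0+V)\psi=E\psi$ are bounded on $[0,\infty)$. One of them satisfies*
$$(\psi,\psi')=e^{i\theta(x)}(\varphi,\varphi')+o(1)\qquad(x\to\infty),$$
*where $\varphi$ is the Floquet solution and $\theta$ is real.*

*On the other hand, for $V_0=0$ there is $V\in L^2$ such that for no $k\in(1,2)$ does a solution with $E=k^2$ have the WKB form $\exp(ikx-\frac i{2k}\int_0^xV)(1+o(1))$.*

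**Theorem C.** *Let $s>2$, and consider the condition*
$$\int_I\big(\log^+\log^+(1/w)\big)^s<\infty.\tag{1.3}$$

1. *Let $w$ be the density of the Dirichlet spectral measure of $-d^2/dx^2+V$ on $[0,\infty)$, where $V$ is real and $\sup_x\int_x^{x+1}|V|<\infty$. If (1.3) holds on an interval $I$, then all solutions are bounded for a.e. $E\in I$.*
2. *Let $w$ be the density of a probability measure on the unit circle, relative to normalized arc length. Let $\varphi_n$ be its orthonormal polynomials and $\alpha_n$ its Verblunsky coefficients. If (1.3) holds on an arc $I$, then $\sup_n|\varphi_n|<\infty$ a.e. on $I$. If also $\alpha_n\to0$, then $|\varphi_n|^2w\to1$ a.e. on $I$. In particular, $|\varphi_n|^2w\to1$ a.e. for every measure in the Szegő class.*

## 2. The general theorems

Let $\mathbb H$ be the upper half-plane, with the hyperbolic distance $d$ given by $|dw|/\operatorname{Im}w$. The closed balls $B(z,R)$ and all neighbourhoods in $\mathbb H$ are hyperbolic. We write $\omega_z$ for the Poisson measure on $\mathbb R$, $|\cdot|$ for outer Lebesgue measure, and $\mathcal M$ for the Hardy–Littlewood maximal operator. Put
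$$\rho=\tanh\frac d2,\qquad \ell(w,w')=-\log\big(1-\rho(w,w')^2\big)=\log\frac{|w-\bar w'|^2}{4\operatorname{Im}w\operatorname{Im}w'} .$$
If either point lies on $\partial\mathbb H$, set $\rho=1$ and $\ell=\infty$. We also write
$$\varepsilon(L)=(1-e^{-L})^{1/2}\le\min(1,\sqrt L),\qquad\langle L\rangle=\sqrt L+L .$$
The function $\rho$ is a metric, $\rho=\varepsilon(\ell)$, $d\asymp\langle\ell\rangle$, and $\ell/d^2$ decreases in $d$. In particular,
$$\ell(w,w'')\le4\max\{\ell(w,w'),\ell(w',w'')\}.\tag{2.1}$$
In Sections 2–7, constants depend only on the exponents involved.

Consider the Riccati equation
$$\dot w=Q_t(w)-zP_t(w),\qquad 0\le t\le T.\tag{2.2}$$
Here $P_t,Q_t$ are real polynomials of degree at most two, with coefficients integrable in $t$, and $P_t\ge0$ on $\mathbb R$. Let $M_{s,t}(z)$ be the Möbius map sending $w(t)$ to $w(s)$. It depends holomorphically on $z$. It is an isometry of $\mathbb H$ for real $z$, and maps $\mathbb H$ into itself when $z\in\mathbb H$ and $s\le t$.

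Given holomorphic maps $m_T:\mathbb H\to\mathbb H$ and $n_0:\mathbb H\to-\mathbb H$, possibly constant, set
$$m_t=M_{t,T}\,m_T\in\mathbb H,\qquad n_t=M_{0,t}^{-1}\,n_0\in-\mathbb H,\qquad u_t(z)=\ell\big(m_t(z),\overline{n_t(z)}\big).$$
We call $u_t$ the *defect*. The *boundary defect*
$$U(\xi)=\ell\big(m_t(\xi+i0),\overline{n_t(\xi+i0)}\big)\in[0,\infty]$$
is defined for a.e. $\xi\in\mathbb R$ and does not depend on $t$.

**Theorem 2.1.** *For $\frac12<r<\infty$,*
$$\int_{\mathbb R}\sup_t\sup_{y,y'>0}\ell\big(m_t(\xi+iy),m_t(\xi+iy')\big)^r\,d\xi\le C_r\int_{\mathbb R}U^r .$$

**Theorem 2.2.** *Let holomorphic maps $m_t:\mathbb H\to\mathbb H$ solve (2.2) for all $t\ge0$, with locally integrable coefficients. Suppose that $\int_I\log^s\big(1+\ell(m_0(\xi+i0),i)\big)d\xi<\infty$ for an interval $I$ and some $s>2$. Then for a.e. $\xi\in I$,*
$$\lim_{y\downarrow0}\ \sup_{t\ge0}\ d\big(m_t(\xi+iy),m_t(\xi+i0)\big)=0 .$$

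The defect plays the role of a squared wave packet coefficient. We follow the scheme of Carleson [Ca], which also underlies [MTT1]. We count disjoint tiles with large coefficient (§5), bound the oscillation at one time (§6), and pass between nearby times (§§4, 7). The hyperbolic comparison of Weyl functions goes back to [BP], and related entropy functions appear in [BD].

The main new ingredient is the counting argument. Where the linear theory subtracts a wave packet, we insert an isometry into the flow. All our quantities are invariant under isometries, so the divergent phase never enters.

## 3. Lowering the defect by an isometry

In this section $m:\mathbb H\to\mathbb H$ and $n:\mathbb H\to-\mathbb H$ are any holomorphic maps. We write $u=\ell(m,\bar n)$ and $\rho=\rho(m,\bar n)$, and $U$ is the boundary defect.

Fix $z\in\mathbb H$ and let $\omega=\omega_z$. Choose a unit disc coordinate in which $m$ becomes $f$ and $\bar n$ becomes $\bar g$, with $g(z)=0$ and $f(z)=\beta\ge0$. Then $f,g$ are holomorphic and
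$$\rho=\frac{|f-\bar g|}{|1-fg|},\qquad\beta=\rho(z).$$
Let $S(w)=(w-\beta)/(1-\beta w)$. Let $u^\sharp$ and $U^\sharp$ be the defects after $f$ is replaced by $Sf$. Direct calculation gives
$$h:=u-u^\sharp=\log(1-\beta^2)-2\log|1-\beta\Gamma|,\qquad\Gamma=\frac{f-g}{1-fg}.$$
Moreover, $1-\beta\Gamma=(1-\beta f)(1-(Sf)g)/(1-fg)$, and each of these three factors has positive real part. Thus $h$ is harmonic with uniformly bounded conjugate. By M. Riesz's theorem, its boundary values satisfy
$$U^\sharp=U-h\ge0,\qquad\int h\,d\omega=u(z),\qquad\|h-u(z)\|_{L^q(\omega)}\le C_q\quad(q<\infty).\tag{3.1}$$

**Lemma 3.1.**

(a) *$\rho(z)\le2\int\rho\,d\omega$ and $\sqrt{u(z)}\le C\int\sqrt U\,d\omega$.*

(b) *If $u\le L$ on $B(z,\frac12)$, the hyperbolic derivatives of $m$ and $n$ at $z$ are at most $C\varepsilon(L)$.*

(c) *The functions $u$ and $u-\ell(m,w)$, for any fixed $w\in\mathbb H$, are subharmonic.*

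*Proof.* The harmonic function $f-\bar g$ has modulus at most $2\rho$. This gives the first part of (a), and also the second part when $u(z)\le4C_2$. When $u(z)>4C_2$, (3.1) gives $U\ge h\ge u(z)/2$ on a set of $\omega$-measure at least $3/4$.

The gradient estimate for $f-\bar g$ gives $\operatorname{Im}z\,|g'(z)|\le C\varepsilon(L)$. This proves (b) for $n$, and the case of $m$ is symmetric.

Part (c) follows from the formula for $\ell$, because $-\log\operatorname{Im}m$ and $-\log|\operatorname{Im}n|$ are subharmonic. ∎

Let $\Psi:[0,\infty]\to[0,\infty]$ be nondecreasing and let $\Lambda,L>0$. Call $(\Psi,\Lambda,L)$ *admissible* if, for all $m,n,z$,
$$\int\Psi(U)\,d\omega\le\Lambda\ \text{ and }\ u(z)\ge L\quad\Longrightarrow\quad\int\Psi(U^\sharp)\,d\omega\le\int\Psi(U)\,d\omega-\frac L2 .$$

**Lemma 3.2.**

(a) *For $\eta>0$ there is $c_\eta\in(0,1]$ such that, for all $A,L>0$, the choice $\Psi(U)=\min(U,A)$, $\Lambda=c_\eta\min(1,L)^{1+\eta}A$ is admissible.*

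(b) *Let $\frac12<p<1$ and $0<L\le\lambda$. There is $A\in[\lambda,\lambda(C\lambda/L)^C]$ for which $\Psi(U)=\min(U,A^{1-p}U^p)$, $\Lambda=A^{1-p}\lambda^p$ is admissible.*

*Proof.* Let $E=\{U\ge A\}$. By concavity, $\Psi(U)-\Psi(U^\sharp)\ge\Psi'(U)h$. Here $\Psi'$ is the right derivative, with $\Psi'(\infty)=0$. The factor $\Psi'(U)$ lies in $[0,1]$ and equals $1$ off $E$. By (3.1), it therefore suffices to prove
$$\int_Eh_+\,d\omega\le\tfrac12u(z).\tag{3.2}$$
By Hölder's inequality, the left side is at most $u(z)\omega(E)+C_\eta\omega(E)^{1/(1+\eta)}$. So (3.2) holds whenever
$$\omega(E)\le c_\eta\min(1,L)^{1+\eta}.\tag{3.3}$$
This proves (a).

In (b) we have $\int_EU^p\,d\omega\le\lambda^p$, and hence $\omega(E)\le(\lambda/A)^p$. Choose $\gamma\in(0,1)$ with $\sigma:=p\gamma-1+\gamma^2/2>0$. Put
$$N=\max\{2/\sigma,\ 1/(2p-1)\},\qquad b=C_0\lambda/L,$$
where the large constant $C_0$ is chosen last.

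If $\lambda\ge b^{-N}$, then $\min(1,L)\ge b^{-N-1}$. So $A=\lambda b^{(2N+3)/p}$ gives (3.3) with $\eta=1$.

Suppose now that $\lambda<b^{-N}$, and take $A=\lambda b^{1/(2p-1)}\le1$. Then
$$\int\rho^2\,d\omega\le\int_{U<A}U\,d\omega+\int_EU^p\,d\omega\le2\lambda^p .$$
By Lemma 3.1(a), $\beta$ is small. Hence $u(z)\ge\beta^2\ge u(z)/2\ge C_0\lambda/(2b)$.

We first bound the tail of $v=1/|1-fg|$. Since $\operatorname{Im}(fg)=\operatorname{Im}((f-\bar g)g)$, we have $|\sin\arg(1-fg)|\le\rho$. Write $(1-fg)^{-\gamma}=e^{x+i\theta}$, so that $e^x=v^\gamma$ and $|\theta|\le\gamma\arcsin\rho$. This function has positive real part and equals $1$ at $z$. Therefore $\int x\,d\omega=0$ and
$$\int(e^x\cos\theta-1-x)\,d\omega\le0 .$$
For a suitable $v_0=v_0(\gamma)$, the integrand is at least $ce^x$ where $v>v_0$, and at least $-C\rho^2$ elsewhere. Thus
$$\int_{v>v_0}v^\gamma\,d\omega\le C\lambda^p.\tag{3.4}$$

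*The set $v\le v_0$.* Writing $\Gamma=(f-\bar g-2i\operatorname{Im}g)/(1-fg)$ shows that $|\operatorname{Re}\Gamma|\le(1+2v)\rho$. So $h_+\le C(\beta\rho+\beta^2)$ on this set. Also $\omega(E)\le1/b$ and
$$\int_E\rho\,d\omega\le\int_E\sqrt U\,d\omega\le A^{1/2-p}\lambda^p=(\lambda/b)^{1/2}\le(2/C_0)^{1/2}\beta .$$
The contribution to (3.2) is at most $CC_0^{-1/2}\beta^2$.

*The set $v>v_0$.* Where $v\le1/(4\beta)$ we have $h_+\le C\beta v\le C(\beta v)^\gamma$, and (3.4) applies. The set $v>1/(4\beta)$ has measure at most $C\beta^\gamma\lambda^p$, and there we use (3.1) with $q=1/(1-\gamma)$. The total contribution is at most
$$C(\beta^\gamma\lambda^p)^\gamma\le C\beta^2\lambda^{p\gamma}(b/\lambda)^{1-\gamma^2/2}\le C\beta^2b\lambda^\sigma\le C\beta^2/C_0 .$$
For large $C_0$ this proves (3.2). ∎

## 4. Comparing different times

For $P(w)=p_2w^2+2p_1w+p_0$, put
$$P[w]=\frac{p_2|w|^2+2p_1\operatorname{Re}w+p_0}{\operatorname{Im}w}.$$
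Let $z=\xi+iy\in\mathbb H$ and $s\le t$. Let $\kappa_z(s,t)\in(0,1]$ be the Lipschitz constant of $M_{s,t}(z)$ on $(\mathbb H,d)$, and define
$$\mu_z(s,t)=-\log\kappa_z(s,t),\qquad D_z(s,t)=\frac y2\int_s^t\big(P_\tau[m_\tau(z)]+P_\tau[\overline{n_\tau(z)}]\big)\,d\tau .$$
Extend these symmetrically in $s,t$. From now on $[s,t]$ denotes the interval between $s$ and $t$ in either order. Note that $D_z$ is a continuous, additive length on the time axis.

**Lemma 4.1.**

(a) *$\mu_z(s,t)$ is continuous in $(s,t)$ and increases with the interval $[s,t]$. Also $\mu_{z'}\le e^{d(z,z')}\mu_z$.*

(b) *$D_z(s,t)\le\mu_z(s,t)+\frac12(u_s(z)+u_t(z))+\log4$.*

(c) *If $y'<y$, then $D_{\xi+iy'}\le D_{\xi+iy}$. There is $c_0>0$ such that, if $u_\tau\le c_0$ on the $\frac12$-neighbourhood of $[\xi+iy',\xi+iy]$ for all $\tau\in[s,t]$, then*
$$D_{\xi+iy'}(s,t)\le(y'/y)^{1/2}D_{\xi+iy}(s,t).$$

(d) *If $u_\tau(z)\le L$ for all $\tau\in[s,t]$, then*
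$$d\big(m_s(z),M_{s,t}(\xi)m_t(z)\big)\le C\langle L\rangle+\varepsilon(L)D_z(s,t).$$

(e) *Let $s\le t\le s'$. Suppose that $u_t(z)\ge L$ and that $u_s,u_t,u_{s'}\le\lambda$ at $z$. Put $\kappa_0=\varepsilon(L)/(12\varepsilon(\lambda))$. Let $\tilde m\in\mathbb H$ and $\tilde n\in-\mathbb H$ solve (2.2) on $[s,s']$ at the same $z$, with defect $\tilde u$. Assume that*

- *either $\kappa_z(t,s')\le\kappa_0$ or $\tilde m_t=m_t$, and*
- *either $\kappa_z(s,t)\le\kappa_0$ or $\tilde n_t=n_t$.*

*Then $\tilde u_\tau\ge L/9$ for some $\tau\in\{s,t,s'\}$.*

*Proof.* Let $s\le t$, $M=M_{s,t}(z)$ and $\kappa=\kappa_z(s,t)$. The image $M(\mathbb H)$ is a disc of hyperbolic radius $R\le\infty$, and $\kappa=\tanh(R/2)$. In particular $\kappa$ depends continuously on $M$. If $\kappa<1$, there are disc coordinates at the times $s$ and $t$ in which $M(w)=\kappa w$. In these coordinates,
$$m_t=\alpha,\quad m_s=\kappa\alpha,\qquad\bar n_s=\beta,\quad\bar n_t=\kappa\beta\tag{4.1}$$
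for some $\alpha,\beta$ in the unit disc.

(a) Monotonicity follows from submultiplicativity of Lipschitz constants. Next, $\mu_z$ is the infimum of $-\log|(B\circ M\circ A)'(0)|$ over conformal maps $A:\mathbb D\to\mathbb H$ and $B:\mathbb H\to\mathbb D$. Each of these functions of $z$ is nonnegative and harmonic, so Harnack's inequality applies.

(b) Along a solution of (2.2) in $\mathbb H$, a variation $\delta w$ satisfies
$$\frac d{dt}\log\frac{|\delta w|}{\operatorname{Im}w}=yP_t[w].$$
For the conjugate equation, which $\bar n$ solves, the sign is reversed. So $e^{-2D}$ is the product of the hyperbolic derivatives of the maps $m_t\mapsto m_s$ and $\bar n_s\mapsto\bar n_t$. Using (4.1),
$$\frac{u_s+u_t}2-D+\mu=\log\frac{|1-\kappa\alpha\bar\beta|^2}{(1-\kappa^2|\alpha|^2)(1-\kappa^2|\beta|^2)}\ge-\log4 .$$
The resulting inequality concerns only a Möbius self-map of $\mathbb H$ and two points. It therefore extends to $\kappa=1$ by continuity.

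(c) The polynomial $P_\tau$ is a sum of squares of real affine functions. Hence $P_\tau[w]$ is a sum of terms $1/\operatorname{Im}(Aw)$ with $A\in SL_2(\mathbb R)$. It follows that $P_\tau[w']\le e^{d(w,w')}P_\tau[w]$. Now use the Schwarz–Pick lemma for the first claim and Lemma 3.1(b) for the second.

(d) Replace $w(\tau)$ by $M_{s,\tau}(\xi)w(\tau)$. This preserves $u_\tau$ and $D_z$. The equations become $\dot m=-iyP(m)$ and $\dot{\bar n}=iyP(\bar n)$, with a transformed $P\ge0$.

We compute the speed of the hyperbolic midpoint of $m$ and $\bar n$. At a given instant we may assume $m=ie^x$ and $\bar n=ie^{-x}$, where $\tanh x=\varepsilon(u_\tau)$. The components of the two hyperbolic velocities normal to the imaginary axis are $\pm2yp_1$, so their effects on the midpoint cancel. The tangential components have mean
$$y(p_0+p_2)\sinh x=\tanh x\cdot\tfrac y2\big(P[m]+P[\bar n]\big).$$
Thus the midpoint travels at most $\varepsilon(L)D_z(s,t)$. It always lies within $C\langle L\rangle$ of $m$.

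(e) Let $\rho^*$ and $\tilde\rho^*$ be the maxima of $\varepsilon(u_\tau)$ and $\varepsilon(\tilde u_\tau)$ over $\tau\in\{s,t,s'\}$. Suppose $\kappa=\kappa_z(t,s')\le\kappa_0\le\frac1{12}$, and use (4.1) on $[t,s']$. The triangle inequality for $\rho$ gives $|\alpha|\le\rho^*+\kappa|\beta|$ and $|\beta|\le\rho^*+\kappa|\alpha|$. So $|\alpha|\le2\rho^*$.

The same reasoning applies to the second pair, in the same coordinates. Hence
$$\rho(m_t,\tilde m_t)\le2\kappa_0(\rho^*+\tilde\rho^*)\le\tfrac13,\qquad d(m_t,\tilde m_t)\le6\kappa_0(\rho^*+\tilde\rho^*).$$
This is trivially true if $\tilde m_t=m_t$, and the same bound holds for $n$.

Let $d_\tau$ and $\tilde d_\tau$ be the distances corresponding to $u_\tau$ and $\tilde u_\tau$. Since $\rho\le d/2$,
$$d_t\le\tilde d_t+12\kappa_0(\rho^*+\tilde\rho^*)\le\tilde d_t+\varepsilon(L)+\tilde\rho^*\le\tfrac12d_t+\tfrac32\max_\tau\tilde d_\tau .$$
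So $\max\tilde d_\tau\ge d_t/3$. As $\ell/d^2$ decreases, $\max\tilde u_\tau\ge L/9$. ∎

## 5. A nonlinear Bessel inequality

Fix $0<L\le\lambda$ and an admissible triple $(\Psi,\Lambda,L/9)$. Put
$$K=e^3\log\frac{12\,\varepsilon(\lambda)}{\varepsilon(L)} .\tag{5.1}$$
A *tile* is a pair $(\zeta,t)\in\mathbb H\times[0,T]$ with two properties:

- $u_t>L$ somewhere on $B(\zeta,2)$;
- for all $z\in B(\zeta,3)$, we have $\sup_\tau u_\tau(z)\le\lambda$ and $\int\Psi(U)\,d\omega_z\le\Lambda$.

Its *rectangle* is the product of the closed intervals
$$J=[\operatorname{Re}\zeta-\operatorname{Im}\zeta,\ \operatorname{Re}\zeta+\operatorname{Im}\zeta],\qquad W=\{s\in[0,T]:\mu_\zeta(s,t)\le K\}.$$

**Lemma 5.1.** *If tiles $(\zeta_j,t_j)$ have pairwise disjoint rectangles $J_j\times W_j$, then*
$$\sum_j|J_j|\le C\,\frac\Lambda L\,\Big|\bigcup_jJ_j\Big| .$$

*Proof.* We may assume the family is finite.

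*Modified flows.* A modification consists of finitely many distinct times $\tau$ and orientation-preserving isometries $S_\tau$ of $\mathbb H$. Solutions of (2.2) are then required to jump according to $w(\tau-)=S_\tau w(\tau+)$. Keep the data $m_T$ at time $T+$ and $n_0$ at time $0-$. This gives holomorphic $\tilde m_t,\tilde n_t$, whose boundary defect $\tilde U$ is again independent of $t$.

Call $z\mapsto\int\Psi(\tilde U)\,d\omega_z$ the *energy*. When finite, it is a nonnegative harmonic function. Inserting a jump $S$ at a new time $\tau$ leaves $\tilde m_{\tau+}$ and $\tilde n_{\tau-}$ unchanged. So it replaces $\tilde U$ by the boundary defect of the pair $(S\tilde m_\tau,\tilde n_\tau)$.

*Brownian motion.* Start Brownian motion on a horizontal line above all the balls $B(\zeta_j,3)$, with Lebesgue measure as initial distribution. Stop it on $\mathbb R$. Under the resulting $\sigma$-finite measure $\mathbb P$, the endpoint has Lebesgue distribution. Say that the path *visits* tile $j$ when it first hits
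$$\Sigma_j=\{z\in B(\zeta_j,3):u_{t_j}(z)\ge L\}.$$
By the maximum principle, every closed curve in $B(\zeta_j,3)$ surrounding $B(\zeta_j,2)$ meets $\Sigma_j$. The paths that contain such a loop have measure at least $c\operatorname{Im}\zeta_j$, by scaling. Also $\omega_z(J_j)\ge c$ on $\Sigma_j$. With $\mathbb P_z$ the law of the motion started at $z$, we obtain
$$\mathbb P(\text{visit }j)\ge c|J_j|,\qquad\mathbb P_z(\text{visit }j)\le C\omega_z(J_j),\qquad\mathbb P(\text{some visit})\le C\Big|\bigcup J_j\Big|.\tag{5.2}$$

*The procedure.* Begin with no jumps. When the path visits tile $j$ at a point $z$, do the following. Simultaneous visits are treated in order of index.

1. If the current energy at $z$ exceeds $\Lambda$, discard all jumps. This lowers the energy at $z$ to at most $\Lambda$.
2. If a jump has ever been inserted at a time in $W_j$, call the visit *blocked* and do nothing more.
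3. Otherwise apply Lemma 4.1(e) on $W_j=[s,s']$ to find $\tau\in\{s,t_j,s'\}$ with $\tilde u_\tau(z)\ge L/9$. Take the least such $\tau$, and insert there the isometry $S$ of Section 3 for $(\tilde m_\tau,\tilde n_\tau,z)$. By admissibility, the energy at $z$ drops by at least $L/18$.

To justify step 3, note that there are no jumps in $W_j$. If $s'<T$, then $\mu_{\zeta_j}(t_j,s')=K$, so $\kappa_z(t_j,s')\le\kappa_0$ by Lemma 4.1(a). If $s'=T$, then $\tilde m_{t_j}=m_{t_j}$. The left endpoint is treated in the same way.

*Counting.* Between visits, the current energy evaluated along the path is a nonnegative supermartingale. It is at most $\Lambda$ at the first visit, and the procedure never increases it. By optional stopping, the number $N$ of insertions satisfies
$$\frac L{18}\,\mathbb EN\le\Lambda\,\mathbb P(\text{some visit}).$$
Suppose a jump is inserted at time $\tau$ while the path is at $z$. The tiles with $\tau\in W_j$ have pairwise disjoint intervals $J_j$. By (5.2) and the strong Markov property, the conditional expected number of visits blocked by this insertion is at most
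$$C\sum_{j:\,\tau\in W_j}\omega_z(J_j)\le C.$$
Every visit either produces an insertion or is blocked. Hence $\sum_j\mathbb P(\text{visit }j)\le(1+C)\,\mathbb EN$, and (5.2) completes the proof. ∎

## 6. Oscillation at a single time

**Lemma 6.1.** *Let $m,n,u$ be as in Section 3, let $x_0+iy_0\in\mathbb H$, and let $L,R>0$. Let $E$ be the set of $\xi$ with $|\xi-x_0|\le2y_0$ for which there is $y\in(0,y_0)$ such that*

- *$u\le L$ on the $1$-neighbourhood of $[\xi+iy,\xi+iy_0]$, and*
- *$d(m(\xi+iy),m(\xi+iy_0))>R\langle L\rangle$.*

*Then $|E|\le Ce^{-cR}y_0$.*

*Proof.* We may take $R$ large. Then $y\le y_0/4$, by Lemma 3.1(b). It suffices to estimate the part $E'$ of $E$ in an interval of length $y_0/10$, with centre $x_*$ say. By Vitali's lemma there are finitely many pairs $(\xi_j,y_j)$ as above, with $\xi_j\in E'$, such that the intervals $[\xi_j-y_j,\xi_j+y_j]$ are disjoint and $\sum y_j\ge c|E'|$. Put
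$$\Omega=\bigcup_j\{x+iy:\ y_j+2|x-\xi_j|<y<y_0\},\qquad z_*=x_*+\tfrac34iy_0 .$$
Each triangle contains the Euclidean disc of radius $y_0/10$ about $z_*$. So $\Omega$ is star-shaped with respect to this disc, and is a Lipschitz domain with uniform constants at scale $y_0$. We have $u\le L$ on the $\frac12$-neighbourhood of $\overline\Omega$.

By disjointness, the tips $\{y=y_j+2|x-\xi_j|,\ |x-\xi_j|\le y_j/4\}$ lie on $\partial\Omega$. On them, Lemma 3.1(b) gives $d(m,m(z_*))\ge(R-C)\langle L\rangle$.

Run Brownian motion from any $z\in\Omega$ until it reaches $\partial\Omega$ or $\ell(m,m(z))$ reaches $2L$. Let $Z$ be the stopping point. By Lemma 3.1(c),
$$\mathbb E\,\ell(m(Z),m(z))\le\mathbb E\,u(Z)-u(z)\le L .$$
So the value $2L$ is reached with probability at most $\frac12$. Iterating with the strong Markov property, we find that the tips have harmonic measure at most $Ce^{-cR}$ in $\Omega$, seen from $z_*$.

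In a Lipschitz domain, harmonic measure and arc length are $A_\infty$-equivalent (Lavrentiev; Dahlberg [Da]). For $\Omega$ this gives
$$\operatorname{length}(X)\le Cy_0\,\omega_\Omega(z_*,X)^c\qquad(X\subset\partial\Omega),$$
with absolute constants. Applying this to the tips gives $\sum y_j\le Ce^{-cR}y_0$. ∎

## 7. Proofs of Theorems 2.1 and 2.2

Fix $\lambda,Y>0$. For integers $j,k\ge0$ put $L_k=4^{-k}\lambda$ and $z_j(\xi)=\xi+iYe^{-j}$. Define
$$X_Y(\xi)=\sup_t\ \operatorname{diam}_d\{m_t(\xi+iy):0<y\le Y\}.$$

**Proposition 7.1.** *For $k\ge1$, let $(\Psi_k,\Lambda_k,L_k/9)$ be admissible and let $R_k\ge k$. Let $\mathcal G\subset\mathbb R$ be bounded. Suppose that for all $\xi\in\mathcal G$, $j\ge0$ and $z\in B(z_j(\xi),3)$,*
$$\sup_tu_t(z)\le\lambda,\qquad\text{and}\qquad\int\Psi_k(U)\,d\omega_z\le\Lambda_k\ \text{ whenever }3k\le j.\tag{7.1}$$
*Call $(z_j(\xi),t)$ a $k$-tile if $\xi\in\mathcal G$, $j\ge3k$, and $u_t>L_k$ somewhere on $B(z_j(\xi),2)$. Let $O_k$ be the union of the intervals $J$ of all $k$-tiles. Then*
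$$X_Y\le C\sum_{k\ge1}R_k\langle L_k\rangle$$
*on $\mathcal G$, outside a set of measure at most $C\sum_{k\ge1}e^{-cR_k}(\Lambda_k/L_k)|O_k|$.*

*Proof.* **The exceptional set.** Each $k$-tile is a tile in the sense of Section 5, with $L=L_k$. Let $K_k$ be the corresponding constant (5.1).

For each $k$, select $k$-tiles successively for $j=3k,3k+1,\dots$. At each stage add a maximal family that keeps the rectangles disjoint. Then the rectangle of every $k$-tile meets that of a selected $k$-tile of at least the same height.

For each selected $(\zeta'',t'')$, remove the set $E$ of Lemma 6.1 for the pair $(m_{t''},n_{t''})$, the point $\zeta''$, and the parameters $L_{k-1},R_k$. By Lemma 5.1, the total measure removed obeys the stated bound.

**Splitting the scales.** Fix a remaining $\xi\in\mathcal G$ and a time $t$. Write $z_j=z_j(\xi)$ and $D_j=D_{z_j}$. By Lemma 4.1(c), $D_j$ is nonincreasing in $j$. Put $\Delta_k=1+C_1L_k$, with $C_1$ chosen below.

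Let $j_k$ be the least $j$ for which there is a $k$-tile $(z_{j'},\tau)$ with $j'\le j$ and $D_j(t,\tau)\le\Delta_k$. Put $j_k=\infty$ if there is none, and put $j_0=\infty$. Then $j_k\ge3k$, and for every $k\ge0$,
$$3k\le j'\le j<j_k,\quad D_j(t,\tau)\le\Delta_k\quad\Longrightarrow\quad u_\tau\le L_k\text{ on }B(z_{j'},2).\tag{7.2}$$
Call the curve $m_t([z_j,z_{j+1}])$ *step $j$*. By (7.2) with $\tau=t$ and Lemma 3.1(b), step $j$ has length at most $C\varepsilon(L_k)$ whenever $3k\le j<j_k$.

For the steps with $j<\min_kj_k$, take $k=\lfloor j/3\rfloor$. Their total length is at most $C\langle\lambda\rangle$. Group the remaining steps according to the least $k$ with $j_k\le j$. Each group is an interval of integers that starts at $j_k$ and lies in $[j_k,j_{k-1})$. So, with $L=L_{k-1}$, it suffices to prove
$$d(m_t(z_{j_k}),m_t(z_j))\le CR_k\langle L\rangle\qquad(j_k\le j<j_{k-1}).\tag{7.3}$$

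Put $l=j_k$ if $L>c_0$, and $l=j_k+\lceil C_2k\rceil$ if $L\le c_0$, with $C_2$ chosen below. The steps in (7.3) that precede $l$ cost at most $Ck\,\varepsilon(L)$. We may therefore assume $l\le j$ and estimate $d(m_t(z_l),m_t(z_j))$.

**Finding a nearby selected time.** Let $(z_{j'},\tau)$ be a tile as in the definition of $j_k$. Its rectangle meets that of a selected $k$-tile $(\zeta'',t'')$, where $\operatorname{Im}\zeta''=Ye^{-j''}$ and $3k\le j''\le j'$. Then $|\xi-\operatorname{Re}\zeta''|\le2\operatorname{Im}\zeta''$, so $d(\zeta'',z_{j''})\le2$. If $\sigma$ lies in both time intervals $W$, then
$$\mu_{z_{j'}}(\tau,\sigma)\le K_k,\qquad\mu_{z_{j''}}(\sigma,t'')\le e^2K_k .$$

We claim that $t''$ belongs to the interval $\mathcal W=\{s:D_l(t,s)\le\Delta_{k-1}\}$. By (7.2), we have $u_s\le L$ on $B(z_\nu,2)$ for all $s\in\mathcal W$ and $j''\le\nu\le l$.

Cover $[t,t'']$ by $[t,\tau]$, $[\tau,\sigma]$ and $[\sigma,t'']$. Apply Lemma 4.1(b) to the intersections of the last two intervals with $\mathcal W$, at $z_{j'}$ and $z_{j''}$ respectively. By monotonicity of $D$, the $D_{j_k}$-length of $\mathcal W\cap[t,t'']$ is at most
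$$\Delta_k+9K_k+2L+3.\tag{7.4}$$

- If $L>c_0$, then $K_k\le C$. For large $C_1$, (7.4) is less than $\Delta_k+\frac34C_1L=\Delta_{k-1}$.
- If $L\le c_0$, then (7.4) is at most $Ck$, because $\varepsilon(\lambda)/\varepsilon(L_k)\le2^k$. By Lemma 4.1(c), the $D_l$-length is at most $Cke^{-C_2k/2}$. For large $C_2$ this is less than $1\le\Delta_{k-1}$.

In both cases $\mathcal W\cap[t,t'']$ has $D_l$-length less than $\Delta_{k-1}$. If $t''$ were outside $\mathcal W$, that length would equal $\Delta_{k-1}$. This proves the claim.

**Conclusion.** For $s\in[t,t'']$ we now have $D_j(t,s)\le D_l(t,s)\le\Delta_{k-1}$. So (7.2) gives $u_s\le L$ on $B(z_\nu,2)$ for $j''\le\nu\le j$. Since $\xi$ was not removed,
$$d(m_{t''}(z_l),m_{t''}(z_j))\le2R_k\langle L\rangle .$$
By Lemma 4.1(d), the single isometry $M_{t,t''}(\xi)$ carries these two points to within
$$C\langle L\rangle+\varepsilon(L)\Delta_{k-1}\le C\langle L\rangle$$
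of $m_t(z_l)$ and $m_t(z_j)$ respectively. This proves (7.3). ∎

**Proof of Theorem 2.1.** Fix $p$ with $\frac12<p<\min(1,r)$, and let $U^*=C(\mathcal M(U^p))^{1/p}$. By Lemma 3.1(a), we can choose $C$ so that
$$\int U^p\,d\omega_z\le U^*(\xi)^p,\qquad\sup_tu_t(z)\le U^*(\xi)$$
for all $z$ within distance $3$ of the vertical line over $\xi$.

Let $I$ be a bounded interval and $\mathcal G=\{\xi\in I:U^*(\xi)\le\lambda\}$. Take $\Psi_k,\Lambda_k$ from Lemma 3.2(b), applied to $L_k/9$ and $\lambda$. Then (7.1) holds, $\Lambda_k/L_k\le C^k$, and $O_k\subset\{U^*>L_k\}$.

Take $R_k=C'k$ with $C'$ large. Then $\sum R_k\langle L_k\rangle\le C\langle\lambda\rangle$. Let $Z$ be the supremum in Theorem 2.1, without the power $r$. Applying Proposition 7.1 and letting $I\uparrow\mathbb R$ and $Y\to\infty$, we get
$$|\{Z>C\lambda\}|\le C\sum_{k\ge0}4^{-2rk}\,|\{U^*>4^{-k}\lambda\}| .$$
Multiplying by $\lambda^{r-1}$ and integrating gives $\int Z^r\le C\int(U^*)^r$. The maximal theorem on $L^{r/p}$ finishes the proof. ∎

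**Proof of Theorem 2.2.** Let $\Phi(U)=\log^s(1+U)$. For a.e. $\xi_0\in I$, the value $w_0=m_0(\xi_0+i0)$ lies in $\mathbb H$, and the averages of $\Phi(\ell(m_0(\xi+i0),w_0))$ over shrinking intervals centred at $\xi_0$ tend to zero. This follows from (2.1) and Lebesgue's differentiation theorem, applied with a countable dense set of base points.

Fix such a $\xi_0$ and take $n_0\equiv\bar w_0$. Then $U=\ell(m_0(\cdot+i0),w_0)$ for every $T$.

Choose $\eta\in(0,1]$ with $\gamma=(1+\eta)/s<\frac12$. For small $\lambda$, put
$$A_k=\exp(L_k^{-\gamma}),\quad\Psi_k=\min(\cdot,A_k),\quad\Lambda_k=c_\eta(L_k/9)^{1+\eta}A_k,\quad R_k=C'L_k^{-\gamma}.$$
These triples are admissible by Lemma 3.2(a). For large $C'$ we have $R_k\ge k$ and $e^{-cR_k}\Lambda_k/L_k\le A_k^{-1}$.

Let $I'$ be an interval centred at $\xi_0$, let $0<\delta<1$, and put
$$Y=\delta|I'|,\qquad\mathcal G=\{\xi\in I':\mathcal M(\Phi(U)1_{3I'})(\xi)\le\delta\}.$$
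For $\xi\in\mathcal G$ and $z\in B(z_j(\xi),3)$,
$$\int_{3I'}\Phi(U)\,d\omega_z\le C\delta,\qquad\omega_z(\mathbb R\setminus3I')\le C\delta e^{-j}.$$
Lemma 3.1(a) then gives $\varepsilon(u_t(z))\le C\delta^{1/(2s)}$. For $j\ge3k$, splitting at $U=\sqrt{A_k}$ gives
$$\int\Psi_k(U)\,d\omega_z\le\sqrt{A_k}+C\delta A_k\big((\log A_k)^{-s}+e^{-3k}\big)\le\sqrt{A_k}+C\delta\lambda^{-2}L_k^{1+\eta}A_k .$$
So (7.1) holds if we first take $\lambda$ small and then $\delta$ small.

For small $\lambda$, the exceptional set of Proposition 7.1 has measure at most $C|I'|\sum A_k^{-1}\le|I'|/4$. For all sufficiently short $I'$, the weak maximal inequality gives $|\mathcal G|\ge\frac34|I'|$. Hence
$$X_Y\le C\lambda^{1/2-\gamma}$$
on at least half of $I'$. This is uniform in $T$, so by monotonicity it holds with the supremum taken over all $t\ge0$.

Thus the set $\{\lim_{Y\downarrow0}X_Y>C\lambda^{1/2-\gamma}\}$ has upper density at most $\frac12$ at almost every point of $I$. Its intersection with $I$ is therefore null. Let $\lambda\to0$. ∎

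## 8. Proofs of Theorems A, B and C

### 8.1. Theorem A

By translation, assume $\operatorname{supp}F\subset[0,T]$. If $(G_1,G_2)$ is a vector solution, then $w=e^{-2ikx}G_1/G_2$ satisfies
$$w'=-2ikw+F-\bar Fw^2 .$$
In the coordinate $W=i(1+w)/(1-w)$ this is (2.2), with $z=k$ and $P=1+W^2$. We work in the disc coordinate $w$ and take $m_T=0$, $n_0=\infty$.

For real $k$, the map $M_{s,t}(k)$ is the action of $G_{[s,t]}^{-1}$ composed with rotations. Hence
$$\ell(0,M_{s,t}(k)0)=\log|a_{[s,t]}|^2,\qquad U=\log|a|^2 .$$
As $y\to\infty$,
$$|m_t(k+iy)|\le2\int_t^T|F(x)|e^{-2y(x-t)}dx\to0 .$$
So Theorem 2.1 bounds $\int\sup_t\ell(0,m_t(k))^r\,dk$. Since
$$d(0,M_{s,t}(k)0)\le d(0,m_s(k))+d(0,m_t(k)),$$
the first claim follows from (2.1). Then (1.2) follows from (1.1) and monotone convergence.

Finally, apply (1.2) to $F1_{[N,\infty)}$. It shows that $\sup_{N\le s\le t}\log|a_{[s,t]}|$ decreases to zero a.e. as $N\to\infty$. So the points $G_{[0,t]}^{-1}0=-\bar b_{[0,t]}/a_{[0,t]}$ are Cauchy in the hyperbolic metric. ∎

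### 8.2. Theorem C

(1) Let $\psi$ be the square-integrable solution at $z=E+iy$, and put $m_x=\psi'(x)/\psi(x)$. Then $m'=V-z-m^2$, which is (2.2) with $P=1$.

For bounded $z$ we have the standard estimate $|\psi(x)|^2+|\psi'(x)|^2\le C\int_x^{x+1}|\psi|^2$. With $N(x)=\int_x^\infty|\psi|^2$, we also have $yN=\operatorname{Im}(\bar\psi\psi')$. These two facts give $N(x+1)\le(1-cy)N(x)$ and
$$\operatorname{Im}m_x\ge cy(1+|m_x|^2),\qquad\Big|\frac{\psi(x')}{\psi(x)}\Big|\le\frac Cye^{-cy(x'-x)}\quad(x'\ge x).\tag{8.1}$$

On the real line, $\ell(m_0,i)=2\log|m_0+i|-\log(4\pi w)$, and the first term is locally integrable. So (1.3) allows us to apply Theorem 2.2. Together with (8.1), it shows that for a.e. $E\in I$ the points $m_x(E+i0)$, $x\ge0$, stay in a compact subset of $\mathbb H$.

For the solution with $\psi'/\psi=m_x(E+i0)$, the quantity $|\psi|^2\operatorname{Im}m_x$ is a positive constant. Hence $\psi$ and $\bar\psi$ are bounded and linearly independent.

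(2) The Schur iterates of the measure satisfy
$$f_n(\zeta)=\frac{\alpha_n+\zeta f_{n+1}(\zeta)}{1+\bar\alpha_n\zeta f_{n+1}(\zeta)} .$$
Put $\zeta=e^{iz}$. Multiplication by $\zeta$ is the backward time-one map of $\dot w=-izw$. The remaining disc automorphism is the time-one map of an equation (2.2) with $P=0$. So the $f_n$ occur among the functions $m_t$ of a flow (2.2).

Khrushchev's formula [Kh] states that, a.e. on the circle,
$$|\varphi_n|^2w=\frac{1-|f_n|^2}{|1-\zeta(\varphi_n/\varphi_n^*)f_n|^2},\qquad\text{where }|\varphi_n/\varphi_n^*|=1.$$
For $n=0$, this formula and the integrability of $\log|1-\zeta f_0|$ verify the hypothesis of Theorem 2.2. For general $n$ it gives $|\log(|\varphi_n|^2w)|\le d(0,f_n)$.

Since $w\not\equiv0$, Rakhmanov's lemma (see [Si]) gives $\sup|\alpha_n|<1$. Hence $\sup_nd(0,f_n(\zeta))<\infty$ for each $|\zeta|<1$. If $\alpha_n\to0$, then $f_n(\zeta)\to0$ there. Theorem 2.2 transfers both properties to almost every point of the arc. ∎

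### 8.3. Theorem B: boundedness and amplitude

We first verify a local Szegő condition, using the triangle argument of Killip [Ki]. Let $I$ be a compact interval inside an open band. Let $\mathcal T\subset\mathbb H$ be the triangle with base $I$ and base angles $\pi/10$.

Let $m^0_x$ and $n^0_x$ be the logarithmic derivatives of the Floquet solutions that decay at $+\infty$ and $-\infty$, the first solution being $\varphi$. They extend continuously to $I$, uniformly in $x$. On $I$ we have $n^0=\overline{m^0}$ and $\operatorname{Im}m^0>0$.

Let $m_x$ belong to the potential $V_0+V$, and put $\delta_x=m_x-m_x^0$ and $g_x=1/(m^0_x-n^0_x)$. The Wronskian identity gives
$$\delta_x=-\frac1{\psi(x)\varphi(x)}\int_x^\infty V\psi\varphi .$$
By (8.1) and Young's inequality, in $\mathcal T$ we have
$$\lim_{x\to\infty}\delta_x=0,\qquad|\delta_0|+\|\delta\|_{L^2(dx)}\le Cy^{-3},\qquad|g_x|\le C/y.\tag{8.2}$$
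The constants are uniform over the truncations $V1_{[0,X]}$.

Work first with such a truncation. The Riccati equations give $(g\delta)'=gV-g\delta^2-\delta$. Therefore
$$\Xi:=\int_0^\infty(\delta-gV)\,dx=g_0\delta_0-\int_0^\infty g\delta^2\,dx,\qquad|\Xi|\le Cy^{-7}.$$
The function $\Xi$ is holomorphic in $\mathcal T$ and continuous on its closure. On $I$, the function $g$ is purely imaginary and $\operatorname{Im}(\bar\psi\psi')$ is constant in $x$. Hence
$$\log\operatorname{Im}m_0=\log\operatorname{Im}m_0^0+2\operatorname{Re}\Xi\quad\text{on }I.$$

Let $\nu$ be harmonic measure for $\mathcal T$ at a fixed interior point $z_0$. Its density on the two upper sides is $O(y^9)$, so $y^{-7}$ is integrable there. The mean value properties of $\Xi$ and $\log|m_0+i|$, together with (8.1), now give $\int_{\partial\mathcal T}\ell(m_0,i)\,d\nu\le C$.

So the nonnegative subharmonic function $\ell(m_0,i)$ has a harmonic majorant in $\mathcal T$ that is at most $C$ at $z_0$. By Harnack's theorem this remains true as $X\to\infty$. By Fatou's theorem, $\ell(m_0(\cdot+i0),i)$ is locally integrable inside $I$. Thus Theorem 2.2 applies, and all solutions are bounded for a.e. $E$, as in §8.2.

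For each fixed $y>0$, (8.1) and (8.2) give $d(m_x(E+iy),m^0_x(E+iy))\to0$ as $x\to\infty$. Theorem 2.2 then gives $d(m_x(E+i0),m^0_x(E))\to0$ for a.e. $E\in I$.

Take the solution with $\psi'/\psi=m_x(E+i0)$, normalized by $\operatorname{Im}(\bar\psi\psi')=\operatorname{Im}(\bar\varphi\varphi')$. Then $|\psi/\varphi|^2=\operatorname{Im}m^0_x/\operatorname{Im}m_x\to1$. The stated asymptotics follow with $\theta=\arg(\psi/\varphi)$. ∎

### 8.4. Theorem B: failure of the WKB phase

We adapt Denisov's idea of accumulating bumps on one side of a frequency [D2].

Fix a nonzero real $\chi\in C_c^\infty(0,1)$. The potential consists of consecutive blocks. For the $n$-th block put $A=2^{-n}$, and choose $\nu$ with $A^2\log\nu\ge n$. The block consists of consecutive intervals $[x_j,x_j+\nu]$, $0\le j\le3\nu/2$, on which
$$V(x)=\frac A\nu\,\chi\Big(\frac{x-x_j}\nu\Big)\cos2k_jx,\qquad k_j=\frac12+\frac j\nu .$$
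The block has squared $L^2$ norm $O(A^2)$, so $V\in L^2$.

Fix $k\in(1,2)$ and suppose a WKB solution $\psi$ exists. The Prüfer angle $\vartheta$ of the real solution $\operatorname{Im}\psi$ satisfies
$$\vartheta'=k-\frac V{2k}+\frac V{2k}\cos2\vartheta .$$
Both $\vartheta/\pi$ and the strictly monotone function $(\arg\psi)/\pi$ count the zeros of $\operatorname{Im}\psi$, up to a bounded error. Hence $\int_0^xV\cos2\vartheta$ is bounded. We show that this is impossible.

Consider a bump with $\Delta=\nu(k-k_j)\ge1$. Put $\Omega=2\Delta/\nu$, $\phi=\vartheta-kx$ and $\alpha(x)=\frac A{4k\nu}\chi(\frac{x-x_j}\nu)$. Then
$$\phi'=-2\alpha\cos2k_jx+\alpha\cos(2(k+k_j)x+2\phi)+\alpha\cos(\Omega x+2\phi).$$
Up to an error $O(A/\nu^2)$, each of the first two terms is the derivative of a function of size $O(A/\nu)$. So there is $\Theta=\Omega x+2\phi+O(A/\nu)$ such that, with integrals taken over the bump,
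$$\Theta'=\Omega+2\alpha\cos\Theta+O(A/\nu^2),\qquad\int\frac V{2k}\cos2\vartheta=\int\alpha\cos\Theta+O(A/\nu).$$
Substituting for $\Omega$ from the first equation and integrating by parts gives
$$\Omega\int\alpha\cos\Theta=-\int\alpha^2-\int\alpha^2\cos2\Theta-\int\alpha'\sin\Theta+O(A/\nu^2).$$
The same step, applied once more, shows that the last two integrals are $O(A/(\nu\Delta))$. So the bump contributes
$$\int\frac V{2k}\cos2\vartheta=-\frac{\|\chi\|_2^2}{32k^2}\,\frac{A^2}\Delta+O\Big(\frac A{\Delta^2}+\frac A\nu\Big).$$
The bumps with $\Delta\ge1$ form an initial segment of the block. Their contributions sum to at most $-cA^2\log\nu+C\le-cn+C$. This contradicts the boundedness of $\int_0^xV\cos2\vartheta$. ∎
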